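\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\kk}{\mathfrak k}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\SSS}{\mathcal S}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Deep Ideals and Cohen-Macaulay Rees Algebras with Prescribed Support}
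\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be an unmixed quotient of a Cohen-Macaulay local ring. We prove that the non-Cohen-Macaulay locus of $R$, and any nowhere dense closed set containing it, is the zero set of an ideal of linear type whose high powers have Cohen-Macaulay Rees algebras. The result also holds on schemes. It combines the conclusions of Kawasaki's arithmetic Macaulayfication and of \v{C}esnavi\v{c}ius' Macaulayfication preserving the Cohen-Macaulay locus, and its proof uses neither. The method extends the asymptotic theory of parameter ideals in generalized Cohen-Macaulay rings to ideals of any height. In particular, the theorems of Cuong and Truong on the index of reducibility and on socle ideals extend to these ideals.
\vspace{.2cm}\\
{\it Key words:} Macaulayfication, Rees algebra, ideal of linear type, index of reducibility, local cohomology.\\
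{\it AMS Classification:} Primary 13A30, 13H10, Secondary 13D45, 14E15.
\end{abstract}

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d$ with residue field $\kk$. For an $R$-module $M$ put $s(M)=\dim_\kk\Soc(M)$. If $\q$ is a parameter ideal, then $s(R/\q)$ is its index of reducibility. The ring $R$ is generalized Cohen-Macaulay when $H^i_\m(R)$ has finite length for all $i<d$.

In such a ring, all parameter ideals $\q$ lying deep enough in $\m$ behave alike. Work of Faltings \cite{F}, Brodmann \cite{Br}, Schenzel \cite{S} and Goto and Yamagishi \cite{GY} shows that $\q$ is of linear type and has a Cohen-Macaulay blow-up. If $d\ge2$ and $\depth R>0$, the Rees algebra $R[\q^{d-1}t]$ is Cohen-Macaulay too. N. T. Cuong and H. L. Truong \cite{CT}, answering questions of Rogers and of Goto and Sakurai \cite{GS}, added that
$$s(R/\q)=\sum_{i=0}^d\binom di s(H^i_\m(R))\qquad\text{and}\qquad(\q:\m)^2=\q(\q:\m),$$
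the second equality under the assumption that $d\ge2$, or that $d=1$ and $R$ has multiplicity greater than one.

When the non-Cohen-Macaulay locus has positive dimension, parameter ideals cannot play this role, because blowing them up leaves the punctured spectrum unchanged. Two substitutes are known. T. Kawasaki \cite{K1,K2} constructed Cohen-Macaulay blow-ups and then Cohen-Macaulay Rees algebras from products of ideals generated by parts of a system of parameters; see also \cite{CC}. His centre usually meets the Cohen-Macaulay locus. K. \v{C}esnavi\v{c}ius \cite{Ce} constructed a Cohen-Macaulay modification which is an isomorphism over that locus, but his theorem gives no Cohen-Macaulay Rees algebra. More recently E. MacBrough \cite{M} obtained modifications which are normal and Cohen-Macaulay. These results leave a basic question: {\it is there an ideal, supported exactly on the non-Cohen-Macaulay locus, which has the properties of a deep parameter ideal, and in particular has a power with Cohen-Macaulay Rees algebra?}

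Our first theorem says that there is, and that the support may be enlarged at will. Following \cite{Ce}, a Noetherian scheme is {\it CM-excellent} if it is universally catenary, its local rings have Cohen-Macaulay formal fibres, and each integral closed subscheme has a non-empty Cohen-Macaulay open subset. Excellent schemes and closed subschemes of Cohen-Macaulay schemes have this property.

\begin{theorem}\label{main}
Let $X$ be a locally equidimensional, CM-excellent Noetherian scheme. Let $Z\subseteq X$ be a closed set which contains no associated point of $X$ and has Cohen-Macaulay complement. Then $Z$ is the zero set of a coherent ideal $\II$ with the following properties.
\begin{enumerate}
\item[(1)] The Rees algebra $\bigoplus_{n\ge0}\II^{rn}$ is Cohen-Macaulay for all large $r$. If $\dim X<\infty$, this holds for all $r\ge\max\{1,\dim X-1\}$.
\item[(2)] The ideal $\II$ is of linear type. Its blow-up $\pi:Y\to X$ is Cohen-Macaulay, every fibre of $\pi$ is a projective space, and $\mathrm R\pi_*\OO_Y=\OO_X$.
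\end{enumerate}
\end{theorem}

None of the hypotheses can be dropped (Corollary \ref{char}). To our knowledge, (1) is new even for regular rings of positive characteristic. For regular varieties of characteristic zero, the assertion for large $r$ follows from principalization and Lipman's criterion \cite{L}. Our blow-ups are usually not normal, so the theorem does not contain that of \cite{M}.

To state the local result behind Theorem \ref{main}, let $I\subseteq R$ be an ideal containing a non-zerodivisor; we allow $I=R$. Put
$$Y=\Proj R[It],\qquad K_j(I)=\RG(Y,\OO_Y(-j))\quad(j\ge0).$$
The depth of a complex $K$ is the least $i$ with $H^i_\m(K)\ne0$. We call $I$ {\it balanced at $\m$} if
\begin{enumerate}
\item[(A)] $R=H^0(Y,\OO_Y)$, and $H^i(Y,\OO_Y(-i))=0$ for all $i\ge1$;
\item[(B)] $\depth K_j(I)\ge\min\{j+1,d\}$ for all $j\ge0$.
\end{enumerate}
At other primes, and at points of a scheme, the notion is defined by localization. The unit ideal is balanced exactly at the Cohen-Macaulay points. Let $U$ be the punctured spectrum of $R$ and $Y^\circ$ its preimage in $Y$. Put
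$$\sigma_0=s(H^1_\m(R)),\qquad\sigma_j=s\big(H^j(Y^\circ,\OO_Y(-j))\big)\quad(1\le j<d).$$

\begin{theorem}\label{local}
Let $R$ be an equidimensional, CM-excellent local ring of positive depth, and let $I$ be balanced at every point of $U$. Then there is an integer $N$ such that the following hold for every ideal $J\subseteq\m^NI$ which is generated by $d$ elements and agrees with $I$ on $U$.
\begin{enumerate}
\item[(1)] $J$ is balanced at every prime of $R$.
\item[(2)] For all $n\ge1$,
$$s(R/J^n)=\sum_{j=0}^{d-1}\binom{n+d-1}{n+j}\binom{n+j-1}{j}\sigma_j.$$
In particular $s(R/J)=\sum_{i=1}^d\binom di\sigma_{i-1}$.
\item[(3)] $(J:\m)^2=J(J:\m)$, unless $R$ is a discrete valuation ring.
\end{enumerate}
Such ideals $J$ exist for every $N$.
\end{theorem}

For $I=R$, the ring is generalized Cohen-Macaulay, the ideals $J$ are the deep parameter ideals, and $\sigma_j=s(H^{j+1}_\m(R))$. We then recover the two theorems of \cite{CT} for rings of positive depth; powers of parameter ideals were treated in \cite{CQT}. The proof of Theorem \ref{main} provides an ideal $I$ as in Theorem \ref{local} for every admissible support $Z$.

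The starting point is the principle, used in \cite{GS,CT} and developed in \cite{CQ}, that deep elements split the extensions coming from modules of finite length. We apply it to the complexes $K_0(I),\dots,K_{d-1}(I)$. Each can be corrected at the closed point by a complex of finite length, and deep elements of $I$ still act on the corrected complexes. Beilinson's resolution of the diagonal \cite{Be} then assembles them into the structure sheaf of the blow-up of $J$. Section 2 collects lemmata on conditions (A) and (B). Section 3 contains the key result, Theorem \ref{key}. The main theorems and their corollaries are proved in Section 4.

\section{Preparatory lemmata}

We keep the notation above, and write $K_j$ for $K_j(I)$ when no confusion can arise. Every ideal that we blow up contains a non-zerodivisor. A complex of $R$-modules is {\it finite} if its cohomology is bounded and finitely generated. The complexes $K_j$ are finite, and their formation commutes with localization.

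If $V$ is a free module of rank $n$ mapping onto $I$, then for every integer $l$ the Koszul complex
\begin{equation}\label{kos}
0\to\textstyle\bigwedge^nV\otimes\OO_Y(l-n)\to\cdots\to V\otimes\OO_Y(l-1)\to\OO_Y(l)\to0
\end{equation}
is exact. The first lemma is Mumford's argument on regularity \cite[Lecture 14]{Mu}; see \cite{Tr} for its relation to $d$-sequences.

\begin{lem}\label{reg}
Suppose that {\rm(A)} holds. Then $H^i(Y,\OO_Y(l))=0$ for $i\ge1$ and $l\ge-i$, and $H^0(Y,\OO_Y(l))=I^l$ for $l\ge0$. Moreover $I$ is of linear type and is generated by at most $\max\{1,d\}$ elements.
\end{lem}

\begin{proof}
By \eqref{kos}, $H^i(Y,\OO_Y(l))$ vanishes if $H^{i+p-1}(Y,\OO_Y(l-p))=0$ for all $p\ge1$. The first assertion follows by induction on $l+i$.

The global sections of \eqref{kos} are exact at the term $\bigwedge^pV$ if $H^q(Y,\OO_Y(l-p-q-1))=0$ for all $q\ge1$. This is so when $l\ge p+1$. The case $p=0$ shows that $\bigoplus_{l\ge0}H^0(Y,\OO_Y(l))$ is generated by $1$ over $\Sym V$. The Rees algebra embeds in it, since $I$ contains a non-zerodivisor, so the two are equal. The case $p=1$ shows that the kernel of $\Sym V\to R[It]$ is generated by linear forms. Thus $I$ is of linear type. If $I\ne R$, its minimal number of generators is therefore its analytic spread, which is at most $d$.
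\end{proof}

\begin{lem}\label{prop}
Let $I$ be generated by $n\ge1$ elements, and let $e\ge0$. If $\depth K_j\ge j+1+e$ for $0\le j<n$, then $\depth K_j\ge\min\{j+1,n\}+e$ for all $j\ge0$.
\end{lem}

\begin{proof}
Let $j\ge n$. For $l=n-j$, the complex \eqref{kos} is a right resolution of $\OO_Y(-j)$. By induction on $j$ we get
$$\depth K_j\ge\min_{1\le p\le n}\{\depth K_{j-p}+p-1\}\ge n+e.\qedhere$$
\end{proof}

The next lemma is a form of the criterion of Sancho de Salas and Lipman \cite{L}.

\begin{lem}\label{rees}
Suppose that {\rm(A)} holds and that $\depth K_j\ge d$ for all $j\ge r$, where $r\ge1$. Then $S=R[I^rt]$ is Cohen-Macaulay.
\end{lem}

\begin{proof}
There is an exact triangle
$$\RG_{S_+}(S)\to S\to\bigoplus_{l\in\mathbb Z}\RG(Y,\OO_Y(rl)).$$
By Lemma \ref{reg}, its first term is zero in degrees $l\ge0$. In degree $l<0$ it is $K_{-rl}[-1]$. Put $\mathfrak M=\m S+S_+$. Applying $\RG_\m$ gives $H^i_{\mathfrak M}(S)=0$ for $i\le d$. As $\dim S\le d+1$, the graded ring $S$ is Cohen-Macaulay at $\mathfrak M$, and hence everywhere.
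\end{proof}

We also need the following case of Grothendieck's finiteness theorem.

\begin{lem}\label{fin}
Let $R$ be equidimensional and CM-excellent, and let $0\le j<d$. Let $K$ be a finite complex with $\depth K_\p\ge\min\{j+1,\hgt\p\}$ for all $\p\in U$. Then $H^i_\m(K)$ has finite length for $i\le j$.
\end{lem}

\begin{proof}
Under a flat local map with Cohen-Macaulay closed fibre, the dimension of the ring and the depth of a finite complex both increase by the dimension of the fibre \cite{Iy}. So the hypothesis on $K$ passes to the completion of $R$, which is equidimensional by Ratliff's theorem \cite[Theorem 31.7]{Ma}. We may therefore assume that $R$ is complete.

Let $D$ be the Matlis dual of $H^i_\m(K)$, a finitely generated module. Take $\p\in U$ and put $e=\dim R/\p\ge1$. By local duality, $D_\p$ vanishes if and only if $H^{i-e}_{\p R_\p}(K_\p)$ does. Since $i-e<j+1$ and $i-e<d-e=\hgt\p$, we get $D_\p=0$.
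\end{proof}

\begin{lem}\label{gen}
Let $d\ge1$, and suppose that $I$ satisfies {\rm(A)} at every point of $U$. Then for every $N$ there are $d$ elements of $\m^NI$ which generate $I$ on $U$.
\end{lem}

\begin{proof}
We follow Forster \cite{Fo}. Write $\mu$ for the minimal number of generators. For a finitely generated module $M$, let $b(M)$ be the maximum of $\mu(M_\p)+\dim R/\p$ over all $\p\in U$ with $M_\p\ne0$. Put $b(M)=0$ if there is no such $\p$. Note that $b(M)\le1$ only if $M$ has finite length. Lemma \ref{reg} gives $b(\m^NI)\le d+1$. It therefore suffices to find, whenever $b(M)>0$, an element $x\in M$ with $b(M/Rx)<b(M)$.

The closed sets $\{\p\mid\mu(M_\p)\ge r\}$, $r\ge1$, have finitely many generic points in all. Choose $x$ with non-zero image in $M\otimes\kappa(\p)$ at each of them. At these points $\mu$ drops by one when we pass to $M/Rx$. Any other $\p\in U$ in the support of $M$ strictly contains one of these points $\p'$ with $\mu(M_{\p'})\ge\mu(M_\p)$. For such $\p$ we already have $\mu(M_\p)+\dim R/\p<b(M)$.
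\end{proof}

\begin{lem}\label{spread}
Let $X$ be locally equidimensional and CM-excellent, and let $\II$ be balanced at a point $\xi$ of height $c\ge1$. Then $\xi$ has an open neighbourhood $\Omega$ such that, at each $x\in\Omega\cap\overline{\{\xi\}}$, condition {\rm(A)} holds and
$$\depth K_j(\II_x)\ge\min\{j+1,c\}+\hgt x-c\qquad\text{for all }j\ge0.$$
In particular $\II$ is balanced at each such $x$.
\end{lem}

\begin{proof}
Shrink $X$ to an affine scheme $\Spec A$, with $\xi$ given by a prime $\p$. We may assume that $A/\p$ is Cohen-Macaulay and, by Lemma \ref{reg}, that $\II$ is generated by $c$ elements. Then (A) concerns only finitely many coherent sheaves, so we may assume that it holds everywhere.

For $0\le j<c$ put $L_j=\Hom_A(C,K_j)$, where $C$ is the Koszul complex on a set of generators of $\p$. At every prime containing $\p$, the complexes $L_j$ and $K_j$ have the same depth. The cohomology modules of $L_j$ are finitely generated over $A/\p$, and by (B) those of degree at most $j$ vanish at $\p$. After a further shrinking, all of these modules are free over $A/\p$.

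Let $x\in V(\p)$ and put $e=\dim(A/\p)_x=\hgt x-c$. Then $\depth(L_j)_x\ge j+1+e$ for $0\le j<c$. Now apply Lemma \ref{prop}.
\end{proof}

\section{The cohomology of deep ideals}

In this section $d\ge1$. Let $V$ be a finite free $R$-module. A {\it $V$-system} is a bounded below complex $W$ of graded $\Sym V$-modules which is zero outside the internal degrees $0,-1,\dots,1-d$ and is finite as a complex of $R$-modules. We write $W_j$ for its part of internal degree $-j$, so that $V$ maps $W_j$ to $W_{j-1}$. Morphisms of systems are taken in the derived category, that is, quasi-isomorphisms are inverted.

We use three constructions. First, a complex of graded modules is {\it truncated} by keeping the internal degrees $\ge1-d$ and then dividing by the positive ones. This operation is exact. Second, a linear map $V'\to V$ makes each $V$-system a $V'$-system, by {\it restriction}. Third, for a finite complex $G$, we let $G\langle j\rangle$ be the system having $G$ in position $j$ and zero elsewhere.

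\begin{lem}\label{lift}
Let $W$ be a $V$-system, let $0\le j<d$, and let $G$ be a finite complex whose cohomology has finite length. Let $\alpha:W_j\to G$, respectively $\beta:G\to W_j$, be a morphism in the derived category of $R$. Then there is an integer $N$ such that, after restriction along any $V'\to V$ with image in $\m^NV$, the morphism is induced by a morphism of $V'$-systems $W\to G\langle j\rangle$, respectively $G\langle j\rangle\to W$.
\end{lem}

\begin{proof}
For $\alpha$, replace $W$ by a bounded complex of finitely generated graded modules and truncate it. Replace $G$ by its minimal injective resolution, whose terms are $\m$-torsion. Now $\alpha$ is represented by a chain map, and some $\m^N$ kills its image. Hence $\alpha(V'W_{j+1})\subseteq\m^N\alpha(W_j)=0$. So $\alpha$, extended by zero, is $\Sym V'$-linear.

For $\beta$, replace $W$ by the truncation of an injective resolution in the category of graded $\Sym V$-modules. The homogeneous components of an injective object are injective over $R$, because $\Sym V$ is flat over $R$. Replace $G$ by a bounded complex of modules of finite length, and let $\m^N$ kill it. Then $\beta$ is represented by a chain map, and $V'\beta(G)\subseteq V\m^N\beta(G)=0$. So $\beta$ is $\Sym V'$-linear.
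\end{proof}

Next we recall Beilinson's construction \cite{Be}. Suppose that $V$ has rank $d$. Put
$$\PP=\Proj\Sym V\cong\PP^{d-1}_R,\qquad\EE=\ker(V\otimes\OO_\PP\to\OO_\PP(1)),\qquad\EE_j=\textstyle\bigwedge^j\EE=\Omega^j_{\PP/R}(j).$$
For a $V$-system $W$, the natural maps $\EE_j\to V\otimes\EE_{j-1}$ and $V\otimes W_j\to W_{j-1}$ give a double complex
$$W_{d-1}\otimes_R\EE_{d-1}\to\cdots\to W_1\otimes_R\EE_1\to W_0\otimes_R\OO_\PP.$$
Let $\BB(W)$ be its total complex. The functor $\BB$ is exact and preserves quasi-isomorphisms. The subsystems $W_{\le j}=W_0\oplus\dots\oplus W_j$ define a filtration of $\BB(W)$ with quotients
\begin{equation}\label{gr}
\BB(W_{\le j})/\BB(W_{\le j-1})=W_j\otimes_R\EE_j[j].
\end{equation}
For $0\le j,l<d$, Bott's formula says that $\RG(\PP,\EE_j(-l))$ is $R[-j]$ if $j=l$, and zero otherwise. Hence
\begin{equation}\label{bott}
\RG(\PP,\BB(W)(-l))\cong W_l\qquad(0\le l<d).
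\end{equation}
For $l=0$ this isomorphism is induced by the inclusion $W_0\otimes\OO_\PP\to\BB(W)$.

We write $\HH^i_\m$ for the local cohomology sheaves on $\PP$ with support in the closed fibre.

\begin{theorem}\label{key}
Let $R$ and $I$ be as in Theorem \ref{local}. There is an integer $N$ with the following property. Let $J=(s_1,\dots,s_d)\subseteq\m^NI$ agree with $I$ on $U$, and embed $Y'=\Proj R[Jt]$ in $\PP=\PP^{d-1}_R$ by $s_1,\dots,s_d$. Then:
\begin{enumerate}
\item[(i)] $J$ is balanced at $\m$;
\item[(ii)] the ideal of $Y'$ in $\PP$ is contained in $\m^2\OO_\PP$;
\item[(iii)] the subsheaf of $\HH^1_\m(\OO_{Y'})$ annihilated by $\m$ is isomorphic to
$$\SSS=\bigoplus_{j=0}^{d-1}(\EE_j\otimes_R\kk)^{\oplus\sigma_j}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
{\it Step 1: correcting the complexes $K_j$.} Choose a finite free module $V_0$ mapping onto $I$, and a finite affine cover of $Y$. The direct sum of the \v{C}ech complexes of the sheaves $\OO_Y(l)$ is a complex of graded $\Sym V_0$-modules. Its truncation is a $V_0$-system $W^0$ with $W^0_j\cong K_j(I)$.

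We shall repeat the following operation. Let $W$ be a $V$-system, and consider an exact triangle $T\to W_j\to G$ or $G\to W_j\to T$ in which the cohomology of $G$ has finite length. Take $N$ from Lemma \ref{lift}, and restrict $W$ along a surjection from a finite free module $V'$ onto $\m^NV$. The cone of the morphism given by that lemma, shifted in the first case, is a $V'$-system. It has $T$ in position $j$, and the other positions are unchanged. It is joined to the restriction of $W$ by a morphism whose cone is a shift of $G\langle j\rangle$.

By Lemma \ref{reg}, the map $R\to K_0$ is an isomorphism on $U$. So one operation replaces $K_0$ by $R$.

Let $1\le j<d$. By Lemma \ref{reg} again, $H^i(K_j)$ vanishes on $U$ for $i\ge j$. So one operation replaces $K_j$ by its truncation $T=\tau_{\le j-1}K_j$. This complex agrees with $K_j$ on $U$, where (B) holds. By Lemma \ref{fin}, the cohomology of $G=\tau_{\le j}\RG_\m(T)$ has finite length. A second operation replaces $T$ by the cone of $G\to T$. This cone has depth at least $j+1$. It has no cohomology in degrees $\ge j$, since neither $T$ nor $G[1]$ has any.

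After these $2d-1$ operations we have a system $W$ such that
\begin{equation}\label{good}
\begin{gathered}
W_0\cong R,\qquad H^i(W_j)=0\quad(i\ge j\ge1),\\
\depth W_j\ge j+1\quad(0\le j<d).
\end{gathered}
\end{equation}
For $j=0$ the last inequality is the hypothesis $\depth R>0$.

Put $\Sigma_j=\Soc H^{j+1}_\m(W_j)$. For $j\ge1$, \eqref{good} gives
$$H^{j+1}_\m(W_j)\cong H^j(U,W_j)\cong H^j(Y^\circ,\OO_Y(-j)).$$
Thus $\dim_\kk\Sigma_j=\sigma_j$ for all $j$. These numbers are finite, because the local cohomology of a finite complex is Artinian. Since $\depth W_j\ge j+1$, there is a morphism $\Sigma_j[-j-1]\to W_j$ inducing the inclusion of the socle on $H^{j+1}_\m$. We also have the projection $W_0\cong R\to R/\m^2$. After one more restriction, Lemma \ref{lift} gives morphisms of systems
\begin{equation}\label{extra}
\beta_j:\Sigma_j[-j-1]\langle j\rangle\to W,\qquad\alpha:W\to(R/\m^2)\langle0\rangle.
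\end{equation}

At this point $W$ is a $V_1$-system for some finite free module $V_1$. The composite $V_1\to V_0\to I$ has image $\m^NI$ for some $N$. We show that this $N$ has the required property.

\medskip\noindent
{\it Step 2: the blow-up of $J$.} Put $V=R^d$, and define $V\to V_1$ by lifting $s_1,\dots,s_d$. Restrict all the systems and morphisms above to $V$, and put $\CC=\BB(W)$. We claim that $\CC\cong\OO_{Y'}$.

We first work over $U$, where $\CC\cong\BB(W^0)$. On $Y\times_R\PP$, the elements $s_i$ define a map $\OO_Y(-1)\boxtimes\EE\to\OO$. Its Koszul complex has the terms $\OO_Y(-j)\boxtimes\EE_j$, and $\BB(W^0)$ is the \v{C}ech complex computing the derived direct image of this Koszul complex on $\PP$. Over $U$ the $s_i$ generate $I$, so they embed $Y^\circ$ as a closed subscheme of $\PP_U$. The zero scheme of our map over $U$ is the graph of this embedding. The graph is a section of a $\PP^{d-1}$-bundle over $Y^\circ$, and is resolved by the Koszul complex. Therefore
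$$\CC|_{\PP_U}\cong\OO_{Y^\circ}.$$

Now we use \eqref{gr} and \eqref{good}. For $j\ge1$, the complex $W_j\otimes\EE_j[j]$ has cohomology in negative degrees only. Hence $\CC$ has no cohomology in positive degrees, and $\OO_\PP\cong W_0\otimes\OO_\PP\to\HH^0(\CC)$ is surjective. Moreover
$$\HH^i_\m(W_j\otimes\EE_j[j])=H^{i+j}_\m(W_j)\otimes_R\EE_j=0\qquad\text{for }i\le0.$$
It follows that $\HH^i_\m(\CC)=0$ for $i\le0$.

If $\HH^i(\CC)$ is the lowest non-zero cohomology sheaf of $\CC$, then its $\m$-torsion is $\HH^i_\m(\CC)$, which is zero. The sheaves $\HH^i(\CC)$ with $i<0$ are supported on the closed fibre, so they all vanish. Thus $\CC$ is a quotient of $\OO_\PP$ which has no $\m$-torsion and restricts to $\OO_{Y^\circ}$. Only one such quotient exists, namely the structure sheaf of the schematic closure of $Y^\circ$. The sheaf $\OO_{Y'}$ is such a quotient, because $\depth R>0$ and $J$ agrees with $I$ on $U$. This proves the claim.

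By \eqref{bott} we now have $K_j(J)\cong W_j$ for $0\le j<d$, and the natural map $R\to K_0(J)$ is an isomorphism. So \eqref{good} gives $H^i(Y',\OO_{Y'}(-i))=0$ for $1\le i<d$. For $i\ge d$ this vanishing is automatic, as $Y'\subseteq\PP^{d-1}_R$. Thus $J$ satisfies (A). Condition (B) follows from \eqref{good} and Lemma \ref{prop} with $n=d$ and $e=0$. This proves (i).

\medskip\noindent
{\it Step 3: the closed fibre.} Apply $\BB$ to the morphism $\alpha$ in \eqref{extra}. We see that the projection $\OO_\PP\to\OO_\PP/\m^2\OO_\PP$ factors through $\OO_{Y'}$. This proves (ii).

Let $\SSS_j$ be the subsheaf of $\HH^1_\m(\BB(W_{\le j}))$ annihilated by $\m$, and put $\SSS_{-1}=0$. The functor $\HH^0_\m$ vanishes on each quotient in \eqref{gr}, so there are exact sequences
$$0\to\SSS_{j-1}\to\SSS_j\to\Sigma_j\otimes_R\EE_j.$$
The morphism $\beta_j$ factors through $W_{\le j}$, as one sees by applying the exact functor $(-)_{\le j}$ to it. Since $\BB(\Sigma_j[-j-1]\langle j\rangle)=\Sigma_j\otimes\EE_j[-1]$, it induces a map $\Sigma_j\otimes\EE_j\to\SSS_j$. By the choice of $\beta_j$, this map is a section of the last arrow in the sequence. Hence $\SSS_j\cong\SSS_{j-1}\oplus(\Sigma_j\otimes\EE_j)$, and (iii) follows.
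\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{local}]
The ideals $J$ exist by Lemma \ref{gen}. Take $N$ as in Theorem \ref{key}. Then (1) follows from part (i) of that theorem, since $J$ agrees with $I$ on $U$.

(2) Let $F$ be a resolution of $\kk$ by finite free modules, and let $C\subseteq\Hom(F_1,R)$ be the module of cocycles. By the Artin-Rees Lemma we may enlarge $N$ so that $C\cap\m^N\Hom(F_1,R)\subseteq\m C$. Then $\Ext^1_R(\kk,\m^N)\to\Ext^1_R(\kk,R)$ is zero, and so is $\Ext^1_R(\kk,J^n)\to\Ext^1_R(\kk,R)$ for every $n\ge1$. As $\depth R>0$, we obtain
$$(J^n:\m)/J^n\cong\Ext^1_R(\kk,J^n)\cong\Soc H^1_\m(J^n).$$
Lemma \ref{reg} gives $J^n\cong\RG(\PP,\OO_{Y'}(n))$. Since $\HH^0_\m(\OO_{Y'})=0$, it follows that $H^1_\m(J^n)=H^0(\PP,\HH^1_\m(\OO_{Y'})(n))$. By Theorem \ref{key}(iii),
\begin{equation}\label{soc}
(J^n:\m)/J^n\cong H^0(\PP,\SSS(n))\qquad(n\ge1).
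\end{equation}
These isomorphisms are compatible with multiplication by the $s_i$. Statement (2) now follows from Bott's formula
$$\dim_\kk H^0(\PP^{d-1}_\kk,\Omega^j(j+n))=\binom{n+d-1}{n+j}\binom{n+j-1}{j}.$$

(3) The sheaves $\Omega^j(j+1)$ on $\PP^{d-1}_\kk$ are $0$-regular. Hence the multiplication $V\otimes H^0(\PP,\SSS(1))\to H^0(\PP,\SSS(2))$ is surjective, and \eqref{soc} gives
$$J^2:\m=J(J:\m).$$

We claim that $\m(J:\m)=\m J$. Let $B$ be the local ring of $Y'$ at the generic point of $\PP^{d-1}_\kk$. By Theorem \ref{key}(ii) this point lies on $Y'$, the maximal ideal of $B$ is $\m B$, and $B$ has the same embedding dimension as $R$. Since $d\ge1$ and $R$ is not a discrete valuation ring, $\m B$ is not principal. Also $JB=s_1B$, where $s_1$ is a non-zerodivisor of $B$.

Suppose that $a\in J:\m$ and $y\in\m$ satisfy $ya\notin\m J$. Write $ya=\sum c_is_i$, where some $c_i$ is a unit. Then $ya=s_1u$ in $B$, with $u$ a unit. For any $z\in\m$ write $za=s_1v$ with $v\in B$. Then $s_1uz=s_1vy$, so $z\in yB$. Thus $\m B=yB$, a contradiction, and the claim is proved.

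It follows that $\m(J:\m)^2=\m J^2$. Hence $(J:\m)^2\subseteq J^2:\m=J(J:\m)$. The other inclusion is clear.
\end{proof}

The passage from local rings to schemes is a Noetherian induction of the kind used in \cite{Te,Ce}. Here each step replaces the ideal by a smaller one, and the new blow-up need not dominate the old one.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\II$ be any coherent ideal with zero set $Z$. Each stalk of $\II$ contains a non-zerodivisor, since $Z$ contains no associated point. Let $D(\II)$ be the closure of the set of points at which $\II$ is not balanced. Then $D(\II)\subseteq Z$, because $X\setminus Z$ is Cohen-Macaulay. Choose $\II$ so that $D(\II)$ is minimal. We show that $D(\II)$ is empty.

Suppose not, and let $\xi$ be a generic point of $D(\II)$. The ring $R=\OO_{X,\xi}$ is equidimensional and CM-excellent, and has positive depth. The ideal $I=\II_\xi$ is balanced on the punctured spectrum of $R$. By Theorem \ref{local} there is an ideal $J\subseteq I$ which is balanced at $\xi$ and such that $I/J$ has finite length. Let $\iota:\Spec R\to X$ be the natural map, and put
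$$\II'=\ker\big(\II\to\iota_*(I/J)\big).$$
This is a coherent ideal. Its stalk at $\xi$ is $J$, and it equals $\II$ outside $\overline{\{\xi\}}$. So its zero set is $Z$, and $D(\II')\subseteq D(\II)$.

By Lemma \ref{spread}, $\xi$ has a neighbourhood $\Omega$ such that $\II'$ is balanced at every point of $\Omega\cap\overline{\{\xi\}}$. After shrinking $\Omega$ we have $\Omega\cap D(\II)=\Omega\cap\overline{\{\xi\}}$. Then $\II'$ is balanced on all of $\Omega$, so $\xi\notin D(\II')$. This contradicts minimality. Hence $\II$ is balanced at every point of $X$.

(1) Condition (B) gives $\depth K_j(\II_x)\ge\hgt x$ for $j\ge\hgt x-1$. If $\dim X<\infty$, Lemma \ref{rees} therefore applies at every point when $r\ge\max\{1,\dim X-1\}$. In general, Noetherian induction shows that $Z$ is covered by finitely many sets $\Omega\cap\overline{\{\xi\}}$ as in Lemma \ref{spread}. On such a set, $\depth K_j(\II_x)\ge\hgt x$ for $j\ge\hgt\xi-1$. Outside $Z$ this inequality holds for all $j$. So Lemma \ref{rees} applies at every point for all large $r$.

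(2) The scheme $Y$ is the Proj of the algebra in (1), so it is Cohen-Macaulay. By Lemma \ref{reg}, $\II$ is of linear type and $\mathrm R\pi_*\OO_Y=\OO_X$. The fibre of $\pi$ over $x$ is therefore $\Proj\Sym(\II\otimes\kappa(x))$, a projective space.
\end{proof}

We can now determine all closed sets which support an ideal of positive height with Cohen-Macaulay Rees algebra.

\begin{cor}\label{char}
Let $A$ be a Noetherian ring and $\mathfrak a$ an ideal of positive height. The following are equivalent.
\begin{enumerate}
\item[(i)] There is an ideal $I$ such that $\sqrt I=\sqrt{\mathfrak a}$ and $A[It]$ is Cohen-Macaulay.
\item[(ii)] $A$ is CM-excellent and locally equidimensional, has no embedded primes, and is Cohen-Macaulay outside $V(\mathfrak a)$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{main} shows that (ii) implies (i). Assume (i), and put $S=A[It]$. The ring $A$ is a quotient of $S$, so it is CM-excellent \cite[Remark 1.4]{Ce}. For $\p\notin V(\mathfrak a)$ we have $S_\p=A_\p[t]$, so $A_\p$ is Cohen-Macaulay. The map $\p\mapsto\p A[t]\cap S$ is an order-preserving bijection between the associated primes of $A$ and those of $S$. Hence $A$ has no embedded primes.

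Finally let $A$ be local and let $\p$ be a minimal prime. The corresponding component of $S$ is the Rees algebra of a non-zero ideal of $A/\p$. At the homogeneous maximal ideal it has dimension $\dim A/\p+1$. These dimensions are all equal, since $S$ is Cohen-Macaulay. So $A$ is equidimensional.
\end{proof}

For local rings, the answer to the question of the introduction reads as follows.

\begin{cor}
Let $R$ be an unmixed quotient of a Cohen-Macaulay local ring, of dimension $d\ge2$. Then the non-Cohen-Macaulay locus of $R$ is the zero set of an ideal $J$ of linear type, generated by at most $d$ elements, such that $R[J^rt]$ is Cohen-Macaulay for all $r\ge d-1$.
\end{cor}

\begin{proof}
The locus is closed, because $R$ is CM-excellent, and it contains no associated prime. Apply Theorem \ref{main}. The bound on the number of generators is in Lemma \ref{reg}.
\end{proof}

\begin{cor}
In a Cohen-Macaulay ring, every ideal of positive height has the same radical as an ideal whose Rees algebra and associated graded ring are both Cohen-Macaulay.
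\end{cor}

\begin{proof}
Corollary \ref{char} gives an ideal with the same radical and Cohen-Macaulay Rees algebra. Over a Cohen-Macaulay ring, its associated graded ring is then Cohen-Macaulay by a result of Huneke \cite{H}.
\end{proof}

\end{document}
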